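# Metric TSP within $3/2+\varepsilon$ in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\varepsilon>0$, we give a randomized $\tilde O(m)$-time algorithm that finds a $(3/2+\varepsilon)$-approximate traveling salesman tour in a weighted graph with $n$ vertices and $m$ edges. The best previous bound that we know for this ratio is $\tilde O(m+n^{3/2})$, due to Chekuri and Quanrud (2018).

The algorithm has three parts. The first uses a tree packing to confine the parity correction step of Christofides' algorithm to a multigraph that costs only a constant times the optimum. The second clusters this multigraph recursively and puts a price on leaving a vertex with the wrong parity. The third compresses each cluster to a table of constant size. The last two parts find a minimum $T$-join in any graph, up to an additive error of an arbitrarily small constant fraction of the total edge cost.

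## 1 Introduction

The metric traveling salesman problem asks, given a connected undirected graph $G$ with nonnegative edge costs $c$, for a cheapest closed walk that visits every vertex. We call such a walk a *tour* and write $\mathrm{OPT}$ for the optimal cost. Doubling a minimum spanning tree gives a $2$-approximation in near-linear time. Christofides [8] and Serdyukov [25] obtained the ratio $3/2$ by adding to the tree a minimum $T$-join, where $T$ is the set of its odd-degree vertices. This ratio stood until Karlin, Klein, and Oveis Gharan [17] lowered it by about $10^{-36}$, with a slower algorithm that contains the same join step.

The join is the bottleneck. With the matching algorithm of Gabow and Tarjan [13], it takes $\tilde O(\min\{m^{3/2},\,mn+n^{5/2}\})$ time. Chekuri and Quanrud [4] approximated the Held–Karp linear program in near-linear time, and Koh, Weinstein, and Yingchareonthawornchai [19] later did so in low parallel depth. By sparsifying the fractional solution before computing the join, Chekuri and Quanrud [5] found a $(3/2+\varepsilon)$-approximate tour in $\tilde O(m/\varepsilon^2+n^{3/2}/\varepsilon^3)$ time. This is near-linear only when $m$ is at least about $n^{3/2}$, and to our knowledge it has remained the best bound.

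Progress on matching has not closed the gap. The linear-time approximation of Duan and Pettie [11] may leave a few vertices unmatched, and joining even two of them can cost a constant fraction of $\mathrm{OPT}$. A recent preprint [22] gives an almost-linear-time algorithm for maximum matching, but for unweighted graphs. A weighted analogue would still carry an $n^{o(1)}$ factor.

We remove the $n^{3/2}$ term for every fixed $\varepsilon$.

**Theorem 1.** *A tour of cost at most $(3/2+\varepsilon)\mathrm{OPT}$ can be computed with high probability in $h(\varepsilon)\cdot m\log^{O(1)}n$ time. The exponent of the logarithm does not depend on $\varepsilon$.*

The function $h$ is triply exponential in $O(\varepsilon^{-4}\log(1/\varepsilon))$, so the bound of [5] remains better when $\varepsilon$ is very small. Letting $\varepsilon$ tend to zero slowly enough gives the ratio $3/2+o(1)$ in $\tilde O(m)$ time.

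Theorem 1 rests on two results. The first produces a cheap multigraph whose connectivity is a large constant (Section 3).

**Theorem 2.** *Let $1/n\le\varepsilon\le1/10$. For some $k=\Theta(\varepsilon^{-3})$, one can compute with high probability, in $\mathrm{poly}(1/\varepsilon)\cdot\tilde O(m)$ time, a $k$-edge-connected spanning multigraph $Q$, made of copies of edges of $G$, with $c(Q)\le(1+9\varepsilon)\frac k2\,\mathrm{OPT}$.*

Since $Q$ costs only a constant times $\mathrm{OPT}$, we can afford an error proportional to its entire cost. The second result, which is the main new ingredient, finds joins with such an error (Sections 4 and 5).

**Theorem 3.** *Let $Q$ be a connected multigraph with $m$ edges and nonnegative costs, let $T$ be a vertex set of even size, and let $0<\delta\le1$. A $T$-join whose cost exceeds the minimum by at most $\delta\,c(Q)$ can be computed in $h'(\delta)\cdot m\log^2m$ time, where $h'$ is triply exponential in $O(\delta^{-1}\log(2/\delta))$.*

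The first result uses tools from the minimum cut algorithm of Anderson and Blelloch [2]. Building on Karger [16], that algorithm samples a skeleton, packs trees in it, and evaluates the cuts that cross a tree few times by batches of tree operations. We use the same pipeline, including their batch routine, to locate cuts that are too small. The rule by which we repair those cuts is due to Karlin, Klein, Oveis Gharan, and Zhang [18].

The engine of [2] is a recursive clustering of a tree. Each cluster has at most two boundary vertices and carries a constant-size value computed from its children, and trees are repeatedly compressed onto the vertices that still matter. The clustering of general graphs in our second result resembles this scheme. The obstacle in our setting is that a cluster may have arbitrarily many children, so that computing its value is itself a large matching problem. The prices and the compression step that overcome this are new. They draw on dynamic programming over unbreakable decompositions [10], improvement by short augmentations [23], and Baker's shifting argument [3].

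***Application to the Chinese postman problem.*** The cheapest closed walk that traverses every edge of $G$ costs $c(G)$ plus the cost of a minimum $T$-join, where $T$ is the set of odd-degree vertices [12]. Theorem 3 therefore gives a $(1+\delta)$-approximation for this problem in $O(m\log^2m)$ time for every fixed $\delta$.

## 2 Preliminaries

***Model of computation.*** Our algorithms are sequential, and arithmetic on costs takes unit time. The notation $\tilde O$ hides a fixed power of $\log n$. Edges of a multigraph are counted with multiplicity. We write $\mathrm{cut}(S)$ for the set of edges with exactly one end in $S$.

***Randomness.*** An event holds *with high probability* (w.h.p.) if its failure probability can be made $n^{-a}$, for any constant $a$, by adjusting constants. We use Karger's sampling theorem.

**Lemma 1** (Karger [15]). *Keep each edge of a multigraph independently, with its own probability. If every cut keeps at least a sufficiently large constant times $\varepsilon^{-2}\log n$ edges in expectation, then w.h.p. every cut keeps within a factor $1\pm\varepsilon$ of its expectation.*

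***Joins.*** A *$T$-join* is an edge set whose odd-degree vertices are exactly $T$. A cut is *$T$-odd* if each side contains an odd number of vertices of $T$. A *bond* is a cut with both sides connected. In a connected graph every cut is a disjoint union of bonds, so every $T$-odd cut contains a $T$-odd bond.

**Lemma 2** (Edmonds and Johnson [12]). *If $y\ge0$ puts total weight at least $1$ on every $T$-odd cut, then some $T$-join costs at most $\sum_e c(e)y_e$.*

**Lemma 3** (Goemans and Williamson [14], implemented as in Cole et al. [9]). *A $T$-join of at most three times the minimum cost can be found in $O(m\log^2m)$ time.*

***Batched operations on trees.*** On an edge-weighted tree, $\mathrm{AddPath}(u,v,w)$ adds $w$ to each edge between $u$ and $v$, and $\mathrm{QueryEdge}(e)$ returns the weight of $e$. Anderson and Blelloch evaluate such operations over a rake-compress tree [1]. They assume bounded degree, which can be arranged by splitting vertices.

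**Lemma 4** ([2, Corollary 1]). *A given sequence of $q$ such operations on an $n$-vertex tree can be evaluated in $O(n+q\log(nq))$ time.*

***Lean tree decompositions.*** A tree decomposition assigns a *bag* of vertices to each node of a tree. Every edge lies within some bag, and the bags containing any one vertex form a nonempty subtree. An *adhesion* is the intersection of two adjacent bags. A $(K+1)$-lean decomposition has the two properties below, which are all that we need.

**Lemma 5** (Korhonen [20]). *For a connected graph and an integer $K$, one can compute in $K^{O(K^2)}m$ time a tree decomposition in which every adhesion has at most $K$ vertices, and any two $K$-element subsets of one bag are joined by $K$ vertex-disjoint paths.*

***Christofides' algorithm.*** Let $M$ be a minimum spanning tree and let $T$ be its set of odd-degree vertices. For any $T$-join $J$, the multigraph $M+J$ is connected and Eulerian, so it gives a tour of cost at most $\mathrm{OPT}+c(J)$. Following Wolsey [27], we bound the cost of $J$ through a fractional solution.

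**Lemma 6** (Chekuri and Quanrud [4, 5]). *In $\tilde O(m/\varepsilon^2)$ time one can compute w.h.p. a vector $x\ge0$ that puts weight at least $2$ on every cut and satisfies $\sum_ec(e)x_e\le(1+\varepsilon)\mathrm{OPT}$.*

We may assume that $x_e\le2$ for all $e$, by truncating larger entries.

## 3 Producing the Multigraph

We prove Theorem 2 in three steps.

1. Sample a skeleton from $x$ and pack spanning trees in it.
2. Draw a constant number of random trees from the packing.
3. Duplicate the tree edges whose fundamental cuts are too small.

### 3.1 The skeleton and its packing

Let $\lambda=\Theta(\varepsilon^{-2}\log n)$ be a large enough integer and let $\rho=\lambda/(1-\varepsilon)$. The *skeleton* $H$ contains $\lfloor\rho x_e\rfloor$ copies of each edge $e$, and one more with probability $\rho x_e-\lfloor\rho x_e\rfloor$. It has $O(\rho m)$ edges, and by Lemma 1 it is $2\lambda$-edge-connected w.h.p. We assume this for now. Then $H$ contains $\lambda$ edge-disjoint spanning trees [21].

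We pack trees greedily, as in [24, 2]. Every edge starts with load zero. In each of $t=\lceil4\lambda\varepsilon^{-2}\ln|H|\rceil$ rounds, we take a minimum spanning tree with respect to the loads and increment the loads of its edges.

Each chosen tree is also minimum for the weights $(1+\varepsilon/2)^{\mathrm{load}(e)}$, so it holds at most a $1/\lambda$ fraction of their sum. That sum therefore grows by a factor of at most $1+\varepsilon/(2\lambda)$ per round. Hence every final load is at most
$$\frac{\ln|H|+\varepsilon t/(2\lambda)}{\ln(1+\varepsilon/2)}\le pt,\qquad\text{where }p=\frac{1+\varepsilon}{\lambda}.$$
Let $z_e\le p$ be the fraction of the $t$ trees that contain $e$.

### 3.2 Drawing trees

We combine the packed trees by *swap rounding* [7], which merges them one at a time. Each starts with weight $1$. To merge trees $A$ and $B$ of weights $a$ and $b$, repeat the following until they coincide.

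Choose $e\in A\setminus B$ and $e'\in B\setminus A$ such that $A-e+e'$ and $B-e'+e$ are both trees. With probability $a/(a+b)$ replace $B$ by $B-e'+e$, and otherwise replace $A$ by $A-e+e'$.

The merged tree has weight $a+b$. Chekuri, Vondrák, and Zenklusen [7] prove that the final tree $R$ satisfies $\Pr[e\in R]=z_e$, and that $\Pr[e,e'\in R]\le z_ez_{e'}$ for distinct edges.

A merge takes $O(n\log^2n)$ time with dynamic trees [26] (see also [6]). Given $e\in A\setminus B$, binary search along the path of $B$ between the ends of $e$ finds an edge $e'$ whose ends lie in different components of $A-e$. This edge is a valid partner for $e$.

A *sample* consists of such a tree $R$ together with an extra copy of each $e\in H$, included independently with probability $p-z_e$. Each edge of $H$ then appears $p$ times in expectation. For any fixed cut, the number of sample edges in it has mean at least $2\lambda p\ge2$. Its variance is at most its mean, since it is a sum of indicators with nonpositive covariances.

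### 3.3 Repairing the cuts

Let $r=\lceil2/\varepsilon^3\rceil+1$ and $k=\lceil2(1-\varepsilon)r\rceil$. Draw $r$ independent samples, with trees $R_1,\dots,R_r$, and let $Q_0$ be their union as a multigraph. An edge $e\in R_i$ is *weak* if its fundamental cut in $R_i$ contains fewer than $k$ edges of $Q_0$. As in [18], we form $Q$ by adding one further copy of $e$ for each such pair $(i,e)$.

The weak edges of $R_i$ are found with a single batch of Lemma 4. Starting from zero weights, we perform $\mathrm{AddPath}(u,v,1)$ for every edge $uv$ of $Q_0$ and then query every tree edge.

**Lemma 7.** *The multigraph $Q$ is $k$-edge-connected, and $\mathbb E[c(Q)\mid H]\le(1+\varepsilon)\,r\,p\,c(H)$.*

*Proof.* Consider a cut with fewer than $k$ edges of $Q_0$. Each $R_i$ crosses it either at least twice or exactly once. In the latter case it is the fundamental cut of the crossing edge, so that edge is duplicated. The cut therefore has at least $2r\ge k$ edges in $Q$.

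For the cost, fix $R_i$ and $e\in R_i$. Let $Y$ count the edges of the other $r-1$ samples in the fundamental cut of $e$. Its mean $\mu$ is at least $2(r-1)$, and its variance is at most $\mu$. If $e$ is weak, then $Y<2(1-\varepsilon)r\le(1-\varepsilon/2)\mu$. By Chebyshev's inequality this has probability at most $4/(\varepsilon^2\mu)\le\varepsilon$. Thus $Q_0$ costs $rp\,c(H)$ in expectation, and the duplicates add at most $\varepsilon$ times as much. ∎

We have $\mathbb E[p\,c(H)]\le\frac{(1+\varepsilon)^2}{1-\varepsilon}\mathrm{OPT}$, and we can make the failure probability of the skeleton at most $\varepsilon/4$. By Markov's inequality, with probability $\Omega(\varepsilon)$ the construction succeeds and
$$c(Q)\le\frac{(1+\varepsilon)^4}{1-\varepsilon}\,r\,\mathrm{OPT}\le(1+9\varepsilon)\frac k2\,\mathrm{OPT}.$$
The connectivity argument applies whenever $H$ is connected. We can therefore run $O(\varepsilon^{-1}\log n)$ trials, discard those with a disconnected skeleton, and keep the cheapest result. This proves Theorem 2.

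## 4 Clustering the Graph

We now turn to Theorem 3. In this section and the next, $m$ is the number of edges of $Q$, and $\mathrm{opt}$ is the minimum cost of a $T$-join. Let $K=\lceil12/\delta\rceil$.

We first simplify the instance. If $c(Q)=0$, any join will do. Otherwise, round each cost up to a multiple of $\delta c(Q)/(2m)$, which adds at most $\delta c(Q)/2$ in total, and rescale. Delete loops. Replace each vertex by a path of zero-cost edges with one vertex per incident edge, and put one vertex of the path in $T$ if the original was in $T$. This preserves the costs of joins.

We may thus assume that $Q$ is simple, has maximum degree three, and has integer costs of total $O(m/\delta)$. It suffices to find a join of cost at most $\mathrm{opt}+4c(Q)/K$ in this graph.

### 4.1 Clusters and junctions

Root the decomposition of Lemma 5. Assign each edge to the highest node whose bag contains both its ends. For each node, the edges assigned to its subtree, if there are any, form a *composite cluster*. The *children* of this cluster are the clusters of the child nodes, together with one *leaf cluster* for each edge assigned to the node itself.

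The *boundary* $\partial C$ of a composite cluster consists of the vertices that have edges both inside and outside $C$. The boundary of a leaf consists of its two ends.

The *junctions* of a composite cluster $C$ are the boundary vertices of its children. They include $\partial C$. The *torso* of $C$ is the graph on its junctions in which two are adjacent if they lie on the boundary of a common child. Distances between junctions always refer to the torso.

**Lemma 8.** *The clustering has total size $K^{O(K^2)}m$, and every composite cluster $C$ has the following properties.*

1. *Its boundary has at most $K$ vertices, and each junction lies on the boundary of at most three children.*
2. *Every cut of $Q$ with fewer than $K$ edges has a side containing fewer than $K$ junctions of $C$.*
3. *A junction incident with an edge of a child $D$ lies in $\partial D$. A path within $C$ can pass from one child to another only at a junction. Consequently, consecutive junctions on such a path are adjacent in the torso.*

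*Moreover, each vertex is a non-boundary junction of exactly one cluster.*

*Proof.* The size bound follows from the running time in Lemma 5. A vertex of $\partial C$ occurs in bags both inside and outside the subtree of $C$, so it belongs to the corresponding adhesion. With the degree bound, this gives (1).

It also shows that all junctions of $C$ lie in one bag. If both sides of a cut contained $K$ of them, then $K$ disjoint paths would cross the cut. This gives (2).

A vertex that has edges in two children lies on the boundary of both, which gives (3). Finally, a vertex is a non-boundary junction of precisely the lowest composite cluster that contains all its edges. ∎

Every torso has maximum degree below $3K$. Hence at most
$$b(i)=(3K)^{i+2}$$
junctions lie within distance $i$ of any given set of at most $K$ junctions.

### 4.2 Pricing wrong parities

The *depth* of a junction of $C$ is its distance from $\partial C$, or $\infty$ if there is no path. The depth of a child is the least depth of its boundary vertices, or $\infty$ if it has none. A child is *inner* if its depth is at least $K$. A junction is *deep* if its depth is at least $2K$. By Lemma 8, a vertex is deep in at most one cluster.

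An edge is *owned* by the lowest composite cluster in which it belongs to an inner child. For a deep junction $v$ of $C$, let $E_v$ be the set of edges owned by $C$ that lie in children with a boundary vertex within distance $K$ of $v$. The *price* of $v$ is
$$\pi(v)=3\,c(E_v).$$
Let $\Pi_C$ be the total price of the deep junctions of $C$. An edge has at most one owner, and so it belongs to at most $b(K)$ of the sets $E_v$. Therefore
$$\sum_C\Pi_C\le3\,b(K)\,c(Q).\tag{1}$$

The prices can be computed bottom-up in linear time for fixed $K$. Each cluster reports the cost of its edges that are not yet owned. For a leaf this is its own cost, and for a composite cluster it is the sum of the reports of its non-inner children.

The next lemma shows that $E_v$ accounts for every small bond that cuts $v$ off from most of its cluster.

**Lemma 9.** *Let $\mathrm{cut}(S)$ be a bond with fewer than $K$ edges. Suppose that both sides contain junctions of $C$, that $S$ contains fewer than $K$ of them, and that $v\in S$ is deep in $C$. Then $\mathrm{cut}(S)\subseteq E_v$.*

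*Proof.* Let $e\in\mathrm{cut}(S)$. Take a path inside $S$ from $v$ to the end of $e$ in $S$, and then follow $e$.

As long as this walk uses edges of $C$, every junction that it meets in $S$ is within distance $K-2$ of $v$, because $S$ has at most $K-1$ junctions. These junctions have depth at least $K+2$, so none lies in $\partial C$. The walk therefore never leaves $C$, and $e$ lies in some child $D$.

The last junction met before traversing $e$ belongs to $\partial D$. Hence $D$ is inner and has a boundary vertex within distance $K$ of $v$.

It remains to show that no lower cluster owns $e$. Let $C'$ be a composite cluster that contains $e$ and is $D$ or a descendant of $D$. Let $D'$ be the child of $C'$ containing $e$. By Lemma 8(2), some side $S'$ of the bond contains fewer than $K$ junctions of $C'$.

By hypothesis, $S'$ contains a junction $u$ of $C$. This vertex has an edge outside $D$, since it is either in $\partial D$ or not incident with $D$ at all. Follow a path inside $S'$ from the end of $e$ toward $u$, and stop at the first vertex that has an edge outside $C'$. That vertex is in $\partial C'$, and the path up to it stays in $C'$.

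The first junction of $C'$ on this path is in $\partial D'$, and the path contains at most $K-1$ junctions. So $D'$ has depth at most $K-2$ in $C'$, and it is not inner. ∎

**Corollary 1.** *Let $X$ be a set of deep junctions that contains an even number from each cluster. An $X$-join of cost at most $3c(Q)/K+\pi(X)$ can be found in $O(m\log^2m)$ time.*

*Proof.* Put weight $1/K$ on every edge, and for each $v\in X$ add weight $1$ on $E_v$. Every bond with at least $K$ edges receives weight at least $1$.

Now take an $X$-odd bond with fewer than $K$ edges. For some cluster $C$, an odd number of the members of $X$ that are deep in $C$ lie on one side. Their total number is even, so both sides contain one. By Lemma 8(2), one of the two sides has fewer than $K$ junctions of $C$. Lemma 9 then puts the bond inside $E_v$ for some $v\in X$.

Thus every $X$-odd cut has weight at least $1$. By Lemma 2, some $X$-join costs at most $c(Q)/K+\pi(X)/3$. Apply Lemma 3. ∎

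## 5 Finding Near-Minimum $T$-joins

Corollary 1 lets us solve a relaxed problem. For each composite cluster $C$, add a new vertex, its *apex*. Join each deep junction $v$ of $C$ to this apex by an *apex edge* of cost $\pi(v)$. Call the resulting graph $Q^+$. Apexes do not belong to $T$.

We will find a $T$-join of $Q^+$ of cost at most $\mathrm{opt}+c(Q)/K$, and then replace its apex edges using Corollary 1.

***High-level idea.*** Improving a join may require toggling a very long cycle. When the cycle runs through a narrow part of the graph, that part is summarized by a table and can be crossed in one step. When it runs through a large torso, we can break it into short pieces and send their ends to the apex, paying only a small fraction of the prices. Local search in the torso is therefore almost optimal. For the same reason, a change on the boundary of a cluster can be absorbed near that boundary, so the rest of the cluster can be fixed permanently.

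### 5.1 Tables

Let $C^+$ consist of the edges of $C$ and the apex edges of $C$ and its descendants. Vertices incident with $C^+$ that are not in $\partial C$ are *interior*. Every edge of $Q^+$ at an interior vertex belongs to $C^+$.

We process the clusters bottom-up. Along the way we *freeze* some edges, which means that we decide permanently whether they are in the solution. A *configuration* of $C$ is a subset of $C^+$ that respects these decisions, and in which an interior vertex has odd degree exactly when it is in $T$. Its *state* is the set of boundary vertices that have odd degree. By the handshake lemma, the states of all configurations of $C$ have sizes of the same parity.

We consider the minimum cost of a configuration with state $\sigma$ at three moments:

- $f^*_C(\sigma)$, before anything is frozen;
- $F_C(\sigma)$, after the children of $C$ have been processed;
- $f_C(\sigma)$, after $C$ itself has been processed.

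The minimum is $\infty$ if there is no such configuration. The *table* of $C$ is $f_C$, which has at most $2^K$ entries. For a leaf $e=uv$, nothing is frozen, and the finite entries are $f_e(\emptyset)=0$ and $f_e(\{u,v\})=c(e)$.

We will compute $f_C$ exactly, so that all loss comes from freezing. This is what keeps errors from being amplified at higher levels.

An *assignment* $\alpha$ for $C$ chooses for each child $D$ a state $\sigma_D$ with $f_D(\sigma_D)<\infty$. It also uses the apex edge of each deep junction whose parity would otherwise be wrong. It is *valid* if every other non-boundary junction has the right parity and the number of apex edges used is even. Its *value* is
$$\mathrm{val}(\alpha)=\sum_Df_D(\sigma_D)+\text{the cost of the apex edges used}.$$
A valid assignment determines a state of $C$, and $F_C(\sigma)$ is the least value of a valid assignment with state $\sigma$.

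### 5.2 Short exchanges

Set
$$L=15K\,b(K),\qquad\Lambda=2L+b(2K)+1.$$
Let $\alpha$ be valid. A *move at* a junction $u$ chooses new states for the children that have a boundary vertex within distance $\Lambda$ of $u$. It must keep the assignment valid and leave the state of $C$ unchanged.

Let $\mathrm{gain}(u)\ge0$ be the largest decrease in value that a move at $u$ achieves, and let $\Gamma(\alpha)=\sum_u\mathrm{gain}(u)$.

**Lemma 10.** *Let $\alpha$ be valid with state $\sigma_0$, and let $F_C(\sigma)<\infty$. There is a valid assignment $\alpha'$ with state $\sigma$ that agrees with $\alpha$ on all children of depth at least $\Lambda$ and satisfies*
$$\mathrm{val}(\alpha')\le F_C(\sigma)+3\Gamma(\alpha)+2\Pi_C/L.$$
*If $\sigma=\sigma_0$, the inequality holds for $\alpha'=\alpha$.*

*Proof.* Let $J$ be a configuration that realizes $\alpha$ at cost $\mathrm{val}(\alpha)$. Let $J^*$ be a configuration with state $\sigma$ and cost $F_C(\sigma)$. Their symmetric difference $Z$ contains no frozen edge. Define $s(e)=c(e)$ on $J^*\setminus J$ and $s(e)=-c(e)$ on $J\setminus J^*$, so that $s(Z)=F_C(\sigma)-\mathrm{val}(\alpha)$.

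*Steps.* For a child $D$, the set $Z\cap D^+$ has odd degree only at vertices of $\partial D$. Split it into paths that pair up those vertices, and a remainder in which all degrees are even. Toggling the remainder in $J$ gives another configuration of $D$ with the same state. Since $J$ is optimal on $D$ for that state, the remainder has $s\ge0$, and we discard it.

Call the paths *steps*, and view each as an edge between two adjacent junctions. Each child contributes at most one step ending at a given junction, so the steps form a multigraph of maximum degree three. Its odd-degree vertices are those of $\sigma_0\triangle\sigma$, together with the deep junctions whose apex edge is in $Z$.

Decompose this multigraph into closed trails and open trails, so that each odd-degree vertex is an end of exactly one open trail. By the degree bound, each junction is passed through at most once in total.

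*Pieces.* Along each trail, number the deep junctions that it passes through. For a residue $j$ modulo $L$, break the trails at the junctions whose number is congruent to $j$. Choose $j$ so that the break points have total price at most $\Pi_C/L$.

Each resulting *pi](#)ece* passes through at most $2L$ deep junctions and at most $b(2K)$ others, so it has at most $\Lambda$ steps. A piece is either an unbroken closed trail or has two ends. Each end is a deep junction or a vertex of $\sigma_0\triangle\sigma$.

The *charge* of a piece is the total $s$-value of its steps, plus one term for each end at a deep junction $v$. This term is $\pi(v)$ if the end was created by a break. Otherwise it is the $s$-value of the apex edge of $v$. Each break creates two ends, so
$$\sum_P\mathrm{charge}(P)\le F_C(\sigma)-\mathrm{val}(\alpha)+2\Pi_C/L.\tag{2}$$

*Applying pieces.* To apply a set of pieces to $J$, toggle the edges of their steps, and toggle the apex edge once for each of their ends at a deep junction. This preserves the parity of every interior vertex other than the apex of $C$. The parity of the apex is also preserved, provided that the pieces have an even number of ends in $\partial C$.

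The cost rises by at most the sum of the charges. Indeed, the steps and the original trail ends toggle distinct edges of $Z$, which changes the cost by exactly their $s$-values. Each further toggle, at a break point $v$, adds at most $\pi(v)$.

Consider a piece $P$ with no end in $\partial C$, and let $u$ be a junction on it. Applying $P$ alone gives a configuration with state $\sigma_0$, and the assignment that it induces is obtained from $\alpha$ by a move at $u$. Hence $\mathrm{charge}(P)\ge-\mathrm{gain}(u)$. A junction lies on at most three pieces, so the charges of all such pieces sum to at least $-3\Gamma(\alpha)$.

Now apply all the remaining pieces together. They have $|\sigma_0\triangle\sigma|$ ends in $\partial C$, which is an even number, so the result is a configuration with state $\sigma$. Each of these pieces starts in $\partial C$ and has at most $\Lambda$ steps, so only children of depth less than $\Lambda$ change.

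By (2), this configuration costs at most $F_C(\sigma)+3\Gamma(\alpha)+2\Pi_C/L$. Let $\alpha'$ be the assignment that it induces, whose value is at most this cost. If $\sigma=\sigma_0$, there are no remaining pieces and $\alpha'=\alpha$. ∎

### 5.3 Compressing a cluster

At the outset we compute an arbitrary $T$-join $J_0$ of $Q$ from a spanning tree, and we record its state on every cluster. Each composite cluster is then processed by Algorithm 1.

**Algorithm 1: Compress$(C)$**

1. Let $\alpha$ give each child the state that $J_0$ has on it.
2. Color the junctions greedily with at most $b(2\Lambda+2)$ colors, so that junctions of the same color are more than $2\Lambda+2$ apart.
3. While $\Gamma(\alpha)>\Pi_C/L$, choose the color with the largest total gain, and make a best move at every junction of that color.
4. For every child $D$ of depth at least $\Lambda$, freeze $D^+$ to an optimal configuration for its state in $\alpha$.
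5. Compute $f_C$ by trying all states of the remaining children.

Step 4 only records the chosen states. The edges themselves are recovered at the end by following these records, and the minimizers from Step 5, down from the root.

**Lemma 11.** *For every cluster $C$ and state $\sigma$,*
$$f_C(\sigma)\le f^*_C(\sigma)+\frac5L\sum_{C'}\Pi_{C'},$$
*where $C'$ ranges over the composite clusters at or below $C$. For fixed $K$, all tables are computed in $O(m\log m)$ time.*

*Proof.* We use induction on the clustering. The bound is immediate for leaves.

Suppose that it holds for the children of $C$. Their table entries for the states of $J_0$ are then finite, so Step 1 gives a valid assignment. Call its state $\sigma_0$. Moves at junctions of the same color affect disjoint sets of children and junctions. They can therefore be made together, preserving validity, and their gains add.

When the loop ends, Lemma 10 gives $f_C(\sigma)\le F_C(\sigma)+5\Pi_C/L$ for every $\sigma$. The value of an assignment uses exactly one entry from the table of each child. So $F_C(\sigma)$ exceeds $f_C^*(\sigma)$ by at most the sum of the children's error bounds. This completes the induction.

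For the running time, consider the excess $\mathrm{val}(\alpha)-F_C(\sigma_0)$. It is a nonnegative integer, and it is initially at most the total cost of $Q^+$, which is $O(b(K)m/\delta)$. While the loop continues, the last statement of Lemma 10 bounds the excess by $5\Gamma(\alpha)$. Each iteration lowers it by at least $\Gamma(\alpha)/b(2\Lambda+2)$. There are thus $O(\log m)$ iterations for fixed $K$.

A move involves at most $3b(\Lambda)$ children, and so does Step 5. Each can be optimized by trying at most $2^{3Kb(\Lambda)}$ combinations of states. An iteration therefore takes time linear in the size of the torso. Summing over the clusters gives the stated bound. ∎

Since $\Lambda=K^{O(K)}$, the hidden constant is triply exponential in $O(K\log K)$.

### 5.4 Completing the join and the tour

The root cluster has an empty boundary, so its configurations are $T$-joins of $Q^+$. Every $T$-join of $Q$ is also one of $Q^+$. By Lemma 11, inequality (1), and the choice of $L$, we obtain a $T$-join $J^+$ of $Q^+$ with
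$$c(J^+)\le\mathrm{opt}+\frac{15\,b(K)}{L}\,c(Q)=\mathrm{opt}+\frac{c(Q)}K.$$

Let $X$ be the set of junctions whose apex edge is in $J^+$, and let $J$ consist of the other edges of $J^+$. Then $J$ is a $(T\triangle X)$-join of $Q$. Every apex has even degree, so Corollary 1 applies to $X$ and gives an $X$-join $J'$. The set $J\triangle J'$ is a $T$-join of $Q$, and its cost is at most
$$c(J)+\pi(X)+\frac{3c(Q)}K=c(J^+)+\frac{3c(Q)}K\le\mathrm{opt}+\frac{4c(Q)}K.$$
This proves Theorem 3.

*Proof of Theorem 1.* We may assume that $\varepsilon\le1/10$. If $n<1/\varepsilon$, run Christofides' algorithm directly. Otherwise compute a minimum spanning tree $M$ of $G$, let $T$ be its set of odd-degree vertices, and compute $Q$ by Theorem 2.

Since $Q$ is $k$-edge-connected, Lemma 2 with weight $1/k$ on each edge shows that $Q$ contains a $T$-join of cost at most $c(Q)/k$. Theorem 3 with $\delta=\varepsilon/k=\Theta(\varepsilon^4)$ therefore finds a $T$-join of cost at most
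$$\frac{(1+\varepsilon)\,c(Q)}k\le\frac{(1+\varepsilon)(1+9\varepsilon)}2\,\mathrm{OPT}\le\Big(\frac12+6\varepsilon\Big)\mathrm{OPT}.$$
An Euler tour of $M$ together with this join costs at most $(3/2+6\varepsilon)\mathrm{OPT}$. The multigraph $Q$ has $\mathrm{poly}(1/\varepsilon)\cdot\tilde O(m)$ edges, so the running time is as claimed. Replacing $\varepsilon$ by $\varepsilon/6$ completes the proof. ∎

## 6 Conclusion

The guarantee of Christofides' algorithm can be approached arbitrarily closely in near-linear time on every graph. Our algorithm is not practical, because of its dependence on $\varepsilon$, and it would be valuable to make that dependence polynomial. We also leave open whether the same ratio is possible with near-linear work and polylogarithmic depth, and whether the slightly better ratio of [17] is attainable in near-linear time.
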